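\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[log-Sobolev at arbitrary coupling]{The log-Sobolev inequality with quadratic interactions of arbitrary strength.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study lattice systems of unbounded spins whose quadratic interactions need not be small. Under a local hypothesis that holds at every temperature for the usual models, we prove in every dimension that a Gibbs measure satisfies the log-Sobolev inequality if and only if its Lipschitz functions have Gaussian concentration. For planar ferromagnets with real spins and a general superquadratic phase, we prove that the inequality holds if and only if the susceptibility, defined from the pressure, is finite. At every coupling it therefore holds for all external fields outside a closed set of Lebesgue measure zero.
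\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the logarithmic Sobolev inequality for Gibbs measures on $\Z^d$ with unbounded spins. The basic example has the formal Hamiltonian
\begin{equation}\label{model}
H(x)=\sum_i\big(\phi(x_i)-hx_i\big)+\frac J2\sum_{\{i,j\}:\,i\sim j}(x_i-x_j)^2,\qquad x_i\in\R,
\end{equation}
with a non convex phase $\phi$. Papageorgiou \cite{Pa} studies how the inequality passes from the one site measure $e^{-\phi}dx/Z$ to the Gibbs measure when $J$ is small, with no mixing assumption on the local specification. For large $J$ phase transitions occur and the inequality can fail. Our aim is to determine when it holds, for every $J$, again with no mixing assumption.

Weak interactions are treated in \cite{Z}, \cite{B-H} and \cite{O-R}, among others. Beyond that regime two methods are available.

The first shows that the inequality, taken uniformly in the volume and the boundary conditions, is equivalent to decay of correlations with the same uniformity. See \cite{S-Z} for compact spins and \cite{Y}, \cite{H-M} for unbounded ones. The decay then has to be verified separately.

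The second relies on correlation inequalities. Bauerschmidt and Dagallier \cite{B-D1}, \cite{B-D2} combine the Polchinski flow with the inequality of Ding, Song and Sun \cite{D-S-S}, and cover the Ising and $\varphi^4$ models up to the critical point. See also \cite{A-B-B-D} for the sinh-Gordon model. This method requires special even phases, and its bounds are expressed through the susceptibility at zero field.

Our first result is a converse to Herbst's argument: for lattice systems, Gaussian concentration implies the log-Sobolev inequality. For general measures this is false, even if Talagrand's transport inequality is assumed \cite{C-G}. It is true when the concentration is strong enough to overcome the negative part of the curvature \cite{W}, \cite{O-V}, \cite{M}, and that restriction cannot be removed in general \cite{C-W}. On the lattice we need no relation between the concentration constant and the strength of the interaction. A weaker, bounded differences, form of concentration was known to imply uniqueness of the translation invariant Gibbs measure for finite spins \cite{C-M-R-U}.

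Our second result concerns (\ref{model}) on $\Z^2$, where $\phi$ may be, for instance, any polynomial of even degree at least four with positive leading coefficient. We show that the log-Sobolev inequality holds at the field $h$ exactly when the second difference quotients of the pressure stay bounded at $h$. As the pressure is convex, this is the case for almost every $h$, whatever the value of $J$ and the number and shape of the wells. Nothing of the kind is true for mean field systems, where a metastable state destroys the inequality on whole intervals of fields. The geometric part of the proof adapts the strategy used for the planar random field Ising model by Ding and Xia \cite{D-X} and by Aizenman, Harel and Peled \cite{A-H-P}. In those works the initial estimate comes from the disorder. Here there is no disorder, and it comes from the pressure.

\section{General framework and main results.}
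The spin space $M$ is a complete connected Riemannian manifold, or a connected nilpotent Lie group with a H\"ormander system of left invariant vector fields and its Carnot-Carath\'eodory distance. We write $\nabla_i$ for the (sub)gradient in the spin $x_i$, and $\|\nabla f\|^2=\sum_i\|\nabla_if\|^2$. Let $\cL$ be the class of bounded Lipschitz functions of finitely many spins, and $\Lip(f)=\operatorname{ess\,sup}\|\nabla f\|$.

On the lattice, $i\sim j$ means that $i$ and $j$ are nearest neighbours, $|i|$ is the supremum norm, $B_L(i)=\{j:|j-i|\le L\}$ and $B_L=B_L(0)$. The outer boundary of $\Lambda$ is $\partial\Lambda$. The even and odd sites form the sets $\Gamma_0$ and $\Gamma_1$. For finite $\Lambda$, the probability measure $\E^{\Lambda,\omega}$ has density proportional to $e^{-H^{\Lambda,\omega}}$ with respect to the volume, where
\[
H^{\Lambda,\omega}(x)=\sum_{i\in\Lambda}\phi_i(x_i)+\sum_{\{i,j\}\cap\Lambda\ne\emptyset,\ i\sim j}V_{ij}(x_i,x_j),\qquad x=\omega\text{ off }\Lambda.
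\]
The phases $\phi_i$ are continuous and the interactions $V_{ij}(x_i,x_j)=V_{ji}(x_j,x_i)$ are $C^2$. A Gibbs measure is a probability measure with $\nu\E^\Lambda=\nu$ for all finite $\Lambda$. If all connected components of a set $U$ are finite, $\E^U$ denotes the product of their kernels.

A measure $\nu$ satisfies the log-Sobolev inequality with constant $c$ if
\begin{equation}\label{LS}
\Ent_\nu(f^2):=\nu\Big(f^2\log\frac{f^2}{\nu f^2}\Big)\le c\,\nu\|\nabla f\|^2,\qquad f\in\cL,
\end{equation}
and it has Gaussian concentration with constant $K$ if
\begin{equation}\label{GC}
\log\nu e^{F-\nu F}\le\tfrac K2\Lip(F)^2,\qquad F\in\cL.
\end{equation}
Inequality (\ref{LS}) is stable under products. It implies the Poincar\'e inequality with constant $c/2$ and, by Herbst's argument, (\ref{GC}) with $K=c/2$. We refer to \cite{B-G-L} for these facts and for the Bakry-\'Emery and Holley-Stroock criteria. We make two hypotheses.

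\smallskip
\noindent(H1) The interactions are quadratic, in the sense that $\|\nabla_j(v\cdot\nabla_iV_{ij})\|\le J\|v\|$ for all $i\sim j$ and all vectors $v$, for some $J<\infty$.

\smallskip
\noindent(H2) There are finite constants $c_1\le c_2\le\dots$ such that $\E^{\Lambda,\omega}$ satisfies (\ref{LS}) with constant $c_L$, for every $\omega$ and every $\Lambda$ contained in a cube with $L$ sites per side.

\smallskip
Hypothesis (H1) bounds the mixed derivative, as in \cite{O-R}, whereas \cite{Pa} bounds the growth of $V$ and $\nabla V$. Hypothesis (H2) places no restriction on the growth of $c_L$, so it is not a mixing condition. When $\phi_i=\phi$, the two criteria just mentioned give $c_L\le e^{CL^d}$, at any coupling, in each of the following cases:
\begin{itemize}
\item $M=\R^n$, the $V_{ij}$ are convex, and $\phi$ is a bounded perturbation of a uniformly convex function;
\item $M=\R^n$, the Hessians of the $V_{ij}$ are uniformly bounded, and the least eigenvalue of $\nabla^2\phi$ tends to $+\infty$ at infinity;
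\item the $V_{ij}$ are uniformly bounded and $e^{-\phi}dx/Z$ satisfies (\ref{LS}). This covers compact manifolds, and $\phi=d^p$, $p\ge2$, on the Heisenberg group \cite{H-Z}.
\end{itemize}

\begin{thm}\label{thmA}
Assume (H1) and (H2). A Gibbs measure satisfies the log-Sobolev inequality if and only if it has Gaussian concentration. More precisely, (\ref{GC}) implies (\ref{LS}) with $c=11000\,c_L$, for any integer $L\ge\max\{2,\,5600\,d^3J^2c_1K\}$.
\end{thm}

Neither translation invariance nor a sign of the interaction is assumed. For $M=\R^n$, Talagrand's quadratic transport inequality for the finite dimensional marginals, with a common constant, lies between (\ref{LS}) and (\ref{GC}) \cite{O-V}. Hence it is equivalent to both.

For the second theorem take $d=2$ and the model (\ref{model}), with any $J>0$ and a smooth phase such that, for some $\epsilon>0$,
\begin{equation}\label{phase}
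|x|^\epsilon\le\phi''(x)\le|x|^{1/\epsilon}\qquad\text{for large }|x|.
\end{equation}
No symmetry is required. This model falls under the first case above. A Gibbs measure is \emph{tempered} if $\sup_i\nu|x_i|<\infty$. Let $\nu_N$ be the measure defined by (\ref{model}) on the torus $(\Z/N\Z)^2$ and $Z_N(h)$ its partition function. The pressure is the convex function $p(h)=\lim_NN^{-2}\log Z_N(h)$, and we define the susceptibility by
\[
\chi(h)=\limsup_{t\to0}\frac{p(h+t)+p(h-t)-2p(h)}{t^2}\in[0,\infty].
\]
In particular $\chi(h)=\infty$ at a first order transition.

\begin{thm}\label{thmB}
Consider (\ref{model}) on $\Z^2$, with $J>0$ arbitrary and $\phi$ as in (\ref{phase}). For every $h\in\R$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\chi(h)<\infty$;
\item[(b)] some tempered Gibbs measure satisfies the log-Sobolev inequality;
\item[(c)] there is exactly one tempered Gibbs measure, and it satisfies the log-Sobolev inequality.
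\end{enumerate}
The fields $h$ at which these statements fail form a closed set of Lebesgue measure zero.
\end{thm}

We derive Theorem \ref{thmB} from Theorem \ref{thmA} and three propositions, all in the setting of Theorem \ref{thmB}. Let $\nu_L^\pm$ be the measure $\E^{B_L,\omega}$ with the constant boundary condition $\omega=\pm L$, and put
\[
\delta(L)=\nu_L^+x_0-\nu_L^-x_0.
\]
We say that $\delta$ \emph{decays rapidly} if $\delta(L)=O(L^{-k})$ for every $k$.

\begin{prop}\label{prop1}
If $\chi(h)<\infty$, then $\delta(L)=O(1/L)$.
\end{prop}
\begin{prop}\label{prop2}
If $\delta(L)=O(1/L)$ at the field $h$, then $\delta$ decays rapidly at every field in a neighbourhood of $h$.
\end{prop}
\begin{prop}\label{prop3}
If $\delta$ decays rapidly, then the tempered Gibbs measure is unique and has Gaussian concentration.
\end{prop}

The restriction to the plane comes from matching the first two propositions. In dimension $d$ the second would need the bound $O(L^{1-d})$. We do not know whether Theorem \ref{thmB} holds for $d\ge3$.

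The paper is arranged as follows. Theorem \ref{thmA} is proved in section \ref{secA}. Section \ref{secU} collects moment bounds and comparison inequalities for (\ref{model}). The three propositions are proved in sections \ref{secE}, \ref{secP} and \ref{secS}, and Theorem \ref{thmB} in section \ref{secF}.

\section{Log-Sobolev type inequalities and proof of Theorem \ref{thmA}.}\label{secA}
Let $\nu$ satisfy (\ref{GC}) and let $L$ be as in the theorem. For $s\in\{0,\dots,L-1\}$ put
\[
S_s=\{j\in\Gamma_1:\text{ some coordinate of $j$ is congruent to $s$ or $s+1$ modulo }L\}.
\]
An edge along which a coordinate passes from residue $s$ to residue $s+1$ has an endpoint in $S_s$. So every component of $S_s^c$ lies in a cube with $L$ sites per side.

As in Ledoux's proof \cite{L} of the theorem of \cite{M}, we use the fact that the logarithm of a smoothed density is Lipschitz. The new point is that, after the cubes are integrated out, its gradient is carried by the neighbours of $S_s$. Averaging over $s$ then makes the Lipschitz constant as small as we wish.

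\begin{lem}\label{lemLip}
Let $\rho\in\cL$ satisfy $0\le\rho\le e^b$ and $\nu\rho=1$. Put
\[
u_s=\E^{\Gamma_1}\E^{S_s^c}\rho,\qquad G=\frac1L\sum_s\log u_s.
\]
Then the positive part $G_+$ belongs to $\cL$, and
\[
\nu G_+\le 1/e,\qquad\Lip(G_+)^2\le16d^3J^2c_1b/L.
\]
\end{lem}
\begin{proof}
The function $g=\E^{S_s^c}\rho$ depends on finitely many spins, all in $S_s$. Thus $u_s(x)$ is the integral of $g$ against a finite product $\pi$ of measures $\E^{\{j\},x}$ with $j\in S_s$. It takes values in $(0,e^b]$ and depends only on spins adjacent to $S_s$. For a family of vectors $v=(v_i)$,
\[
v\cdot\nabla u_s(x)=-\Cov_\pi(g,W),\qquad W(y)=\sum_j\sum_{i\sim j}v_i\cdot\nabla_iV_{ij}(x_i,y_j).
\]
Differentiation under the integral is allowed because $\nabla_iV_{ij}$ grows at most linearly in $y_j$ and $\pi$ has Gaussian tails. By (H1), $\Lip(W)\le2dJ\|v\|$. The density $g/u_s(x)$ has entropy at most $b-\log u_s(x)$ with respect to $\pi$. The entropy inequality and Herbst's bound for $\pi$ give, for every $t>0$,
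\[
t\,|v\cdot\nabla\log u_s|\le b-\log u_s+c_1t^2d^2J^2\|v\|^2.
\]
Optimizing in $t$ and $v$ we get $\|\nabla\log u_s\|^2\le4d^2J^2c_1(b-\log u_s)$.

A given site is adjacent to $S_s$ for at most $4d$ values of $s$. By the Cauchy-Schwarz inequality at each site,
\[
\|\nabla G\|^2\le\frac{4d}{L^2}\sum_s\|\nabla\log u_s\|^2\le\frac{16d^3J^2c_1}{L}(b-G).
\]
On $\{G>0\}$ this is the required bound. Finally $G_+\le e^{G-1}\le(eL)^{-1}\sum_su_s$ and $\nu u_s=1$.
\end{proof}

This gives the inequality for functions whose supremum is controlled by their entropy.

\begin{lem}\label{lemFlat}
Let $f\in\cL$, $\nu f^2=1$ and $\eta=\Ent_\nu(f^2)$. If $\eta\ge\log2$ and $f^2\le e^{7\eta}$, then $\eta\le8c_L\,\nu\|\nabla f\|^2$.
\end{lem}
\begin{proof}
Put $\rho=f^2$ and $\rho_1=\E^{\Gamma_1}\rho$. By (H2) and the product property,
\[
0\le\eta-\nu(\rho_1\log\rho_1)\le c_1\nu\|\nabla f\|^2.
\]
Apply Jensen's inequality for $\E^{\Gamma_1}$ to the convex function $(y,z)\mapsto y\log(y/z)$, and then use (H2) again:
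\[
\nu\Big(\rho_1\log\frac{\rho_1}{u_s}\Big)\le\nu\Big(\rho\log\frac{\rho}{\E^{S_s^c}\rho}\Big)\le c_L\nu\|\nabla f\|^2.
\]
Averaging over $s$ we find $\eta\le2c_L\nu\|\nabla f\|^2+\nu(\rho_1G_+)$. The entropy inequality, (\ref{GC}) and Lemma \ref{lemLip} with $b=7\eta$ give
\[
\nu(\rho_1G_+)\le\nu G_++\sqrt{2K\eta}\,\Lip(G_+)\le\frac1e+\eta\sqrt{\frac{224\,d^3J^2c_1K}{L}}\le\Big(\frac1{e\log2}+\frac15\Big)\eta\le\frac34\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We use Maz'ya's truncation method, as in \cite{B-R}. Suppose first that $f\in\cL$ satisfies $f\ge0$, $\nu(f>0)\le1/2$ and $\nu f^2=1$. For $k\in\Z$ let
\[
a_k=\nu(f>2^k),\qquad t_k=4^ka_k\log(1/a_k),\qquad f_k=\min\{(f-2^k)_+,2^k\},
\]
with $t_k=0$ if $a_k=0$. Since $a_k\le1/2$, we have $\log(64/a_k)\le7\log(1/a_k)$.

If $a_{k+1}\le a_k/64$, then $t_{k+1}\le\frac{28}{64}t_k$. Otherwise, the density $f_k^2/\nu f_k^2$ is at most $1/a_{k+1}\le a_k^{-7}$. Its entropy is at least $\log(1/a_k)$, because it vanishes outside a set of measure $a_k$. So Lemma \ref{lemFlat} applies, and as $\nu f_k^2\ge4^ka_{k+1}$,
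\[
t_{k+1}\le28\Ent_\nu(f_k^2)\le224\,c_L\nu\|\nabla f_k\|^2.
\]
In both cases $t_{k+1}\le\frac12t_k+224\,c_L\nu\|\nabla f_k\|^2$. The sum of the $t_k$ is finite since $f$ is bounded, and therefore $\sum_kt_k\le448\,c_L\nu\|\nabla f\|^2$.

We have $4^ka_k\le1$. On $\{2^k<f\le2^{k+1}\}$ it follows that $\log f^2\le\log(4/a_k)\le3\log(1/a_k)$. Hence $\Ent_\nu(f^2)\le12\sum_kt_k$. Also $\nu f^2\le\sum_k4^{k+1}a_k\le6\sum_kt_k$. Thus
\begin{equation}\label{half}
\Ent_\nu(f^2)+2\nu f^2\le11000\,c_L\,\nu\|\nabla f\|^2,
\end{equation}
and by homogeneity the normalization of $f$ can be dropped.

For general $f$ with median $m$, Rothaus' lemma \cite[Lemma 5.1.4]{B-G-L} gives
\[
\Ent_\nu(f^2)\le\Ent_\nu((f-m)^2)+2\nu(f-m)^2.
\]
Entropy is subadditive, so (\ref{half}) for $(f-m)_+$ and $(f-m)_-$ proves (\ref{LS}). The opposite implication is Herbst's argument.
\end{proof}

\section{Moment bounds and comparison inequalities.}\label{secU}
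From now on we work in the setting of Theorem \ref{thmB}. Positive constants $C,c$ may depend on $\phi,J,h$, and all scales are taken large. In this section the constants are uniform for $h$ in bounded sets.

We use the classical monotonicity properties of ferromagnets. The measures $\nu_N$ satisfy the FKG inequality, and $\E^{\Lambda,\omega}$ is stochastically increasing in $\omega$. The Langevin dynamics
\begin{equation}\label{lang}
dX_i=\Big(J\sum_{j\sim i}(X_j-X_i)-\phi'(X_i)+h\Big)dt+\sqrt2\,dW_i,
\end{equation}
run on a torus or in a box with frozen boundary spins, preserves the coordinatewise order when the same Brownian motions are used.

By (\ref{phase}), for every $\lambda>0$,
\begin{equation}\label{conv}
(y-z)(\phi'(y)-\phi'(z))\ge\lambda(y-z)^2-C_\lambda|y-z|.
\end{equation}
The measure $\E^{\{i\},\omega}$ is $\mu_a(dy)\propto e^{(a+h)y-\phi(y)-2Jy^2}dy$, with local field $a=J\sum_{j\sim i}\omega_j$. By (H2) the variance of $\mu_a$ is bounded in $a$. Writing $D(\cdot\,|\,\cdot)$ for relative entropy, we deduce
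\begin{equation}\label{onesite}
D(\mu_a|\mu_{a'})\le C(a-a')^2,\qquad\|\mu_a-\mu_{a'}\|_{TV}\le C|a-a'|.
\end{equation}

We shall use the following iteration twice. If finite numbers satisfy $n_i\le A+\frac18\sum_{j\sim i}n_j$ on a finite set $\Lambda$, with $A\ge0$, then
\begin{equation}\label{iter}
n_i\le2A+\sum_{j\in\partial\Lambda}w_{ij}n_j,\qquad\text{where }w_{ij}\ge0,\quad\sum_jw_{ij}\le2^{-\dist(i,\partial\Lambda)}.
\end{equation}
Here $w_{ij}$ is the probability that a simple random walk from $i$, killed with probability $1/2$ at each step, leaves $\Lambda$ at $j$.

\begin{lem}\label{lemU}
We have $\log\E^{\Lambda,\omega}e^{|x_i|}\le C_0+\sum_{j\in\partial\Lambda}w_{ij}|\omega_j|$. If $\pi$ is $\nu_N$ or a tempered Gibbs measure, then $\log\pi e^{|x_i|}\le C_0$.
\end{lem}
\begin{proof}
Integration by parts gives $\mu_a[y(\phi'-h+4Jy)]=1+a\mu_ay$. With (\ref{conv}) this implies $\mu_a|y|\le C+|a|/(8J)$. By Herbst's bound,
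\[
\E^{\{i\},\omega}e^{|x_i|}\le\exp\Big(C+\frac18\sum_{j\sim i}|\omega_j|\Big).
\]
By H\"older's inequality, the numbers $n_i=\log\E^{\Lambda,\omega}e^{|x_i|}$ satisfy the hypothesis of (\ref{iter}). The same recursion gives the bound on the torus. For a tempered measure let $\Lambda=B_L$ grow, and note that $\sum_jw_{ij}|\omega_j|\to0$ in $L^1(\pi)$.
\end{proof}

In particular the measures $\nu_N$ are tight, and their limit points are translation invariant tempered Gibbs measures.

Call $\pi$ \emph{regular} on a box $B$ if $\pi\E^B=\pi$ and $\log\pi e^{|x_j|}\le C_0+1$ for $j\in B\cup\partial B$. Tempered Gibbs measures are regular on every box, and so is $\nu_N$ on every box that fits in the torus. The measures $\nu_L^\pm$ are regular on every box contained in $B_{0.9L}$.

\begin{lem}\label{lemS}
Let $\pi$ be regular on $B_L$. There is a coupling $(X^-,X,X^+)$ of $\nu_L^-,\pi,\nu_L^+$ such that $X^-\le X\le X^+$ on $B_L\cup\partial B_L$ with probability at least $1-CLe^{-L}$. Consequently
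\[
\nu_L^-x_i-e^{-cL}\le\pi x_i\le\nu_L^+x_i+e^{-cL},\qquad i\in B_{L/2}.
\]
\end{lem}
\begin{proof}
With the stated probability, all spins of $X$ on $\partial B_L$ lie in $[-L,L]$. On this event use monotonicity in the boundary condition. On its complement use the Cauchy-Schwarz inequality.
\end{proof}
We apply the lemma freely to translated boxes. It gives in particular
\begin{equation}\label{mono}
\delta(L')\le\delta(L)+2e^{-cL}\qquad\text{for }L'\ge2L.
\end{equation}
The last lemma of the section is of a classical type, see \cite{L-P}.

\begin{lem}\label{lemP}
The limit $p(h)$ exists. Put $\Sigma_L=\sum_{i\in B_L}x_i$. Every tempered Gibbs measure $\pi$ satisfies
\begin{equation}\label{plower}
\liminf_{L\to\infty}|B_L|^{-1}\log\pi e^{t\Sigma_L}\ge p(h+t)-p(h),\qquad t\in\R.
\end{equation}
Every limit point $\nu$ of the sequence $(\nu_{k!})$ satisfies, for all $L$ and $t$,
\begin{equation}\label{pupper}
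\log\nu e^{t\Sigma_L}\le|B_L|\,(p(h+t)-p(h)).
\end{equation}
\end{lem}
\begin{proof}
Write $H$ as a sum of one site terms and of bond terms $-Jx_ix_j$. Lemma \ref{lemU} remains true if each bond term is multiplied by a number in $[0,1]$. By interpolation, deleting $b$ bond terms changes the logarithm of a partition function by at most $Cb(1+\max|\omega_j|)^2$. Cutting into squares of a fixed large size, we see that $p$ exists. We also see that the boxes $B_L$ give the same limit, uniformly over boundary conditions with $|\omega_j|\le L^{1/4}$. These boundary conditions have $\pi$-probability tending to one, and $\E^{B_L,\omega}e^{t\Sigma_L}$ is the ratio of the partition functions at $h+t$ and $h$. This proves (\ref{plower}).

If $2L+1$ divides $N$, tile the torus with copies of $B_L$. For either sign of $t$, the FKG inequality gives
\[
(\nu_Ne^{t\Sigma_L})^{N^2/|B_L|}\le Z_N(h+t)/Z_N(h).
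\]
Fatou's lemma yields (\ref{pupper}).
\end{proof}

\section{The entropy bound and proof of Proposition \ref{prop1}.}\label{secE}
Fix $\nu$ as in (\ref{pupper}). We first bound the entropy that a boundary condition produces in a smaller box by the perimeter of that box times $\delta$.

\begin{lem}\label{lemE}
Let $\pi=\nu_{4L}^+$ or $\nu_{4L}^-$. The marginals on $B_L$ satisfy
\[
D(\pi_{B_L}|\nu_{B_L})\le CL\,(\delta(L)+e^{-cL}).
\]
\end{lem}
\begin{proof}
Consider the sign $+$, the other being symmetric. Couple $X\sim\pi$ and $Y\sim\nu$ by Lemma \ref{lemS}. Run (\ref{lang}) in $B_{4L}$ for both, with frozen boundary spins and common Brownian motions. The two laws are preserved. Outside an event of probability $e^{-cL}$, the difference $u=X-Y$ is nonnegative at all times. For $i\in B_{2L}$ both laws are regular on $B_L(i)$, so at all times
\[
E|u_i|\le\pi x_i-\nu x_i+e^{-cL}\le\delta(L)+Ce^{-cL}.
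\]
By (\ref{conv}) with $\lambda=2J$,
\[
\frac d{dt}u_i^2\le J\sum_{j\sim i}u_j^2-8Ju_i^2+C|u_i|.
\]
Hence the numbers $n_i=\limsup_{t\to\infty}Eu_i^2$ satisfy the hypothesis of (\ref{iter}) on $B_{2L}$, with $A=C(\delta(L)+e^{-cL})$. They are bounded on $\partial B_{2L}$ by Lemma \ref{lemU}. At a large time we therefore have a coupling with
\begin{equation}\label{second}
Eu_i^2\le C(\delta(L)+e^{-cL}),\qquad i\in B_{L+3}.
\end{equation}

The set $S=\Gamma_1\cap(B_{L+2}\setminus B_L)$ separates $B_L$ from infinity. So the conditional law of $x_{B_L}$ given $x_S$ is the same under $\pi$ and $\nu$. Given the even spins, $x_S$ has law $\prod_{j\in S}\mu_{a_j}$ under both measures, where $a_j$ is the local field at $j$. By data processing, joint convexity of $D$ and (\ref{onesite}),
\[
D(\pi_{B_L}|\nu_{B_L})\le D(\pi_S|\nu_S)\le C\sum_{j\in S}\sum_{i\sim j}Eu_i^2.
\]
Since $|S|\le CL$, the lemma follows from (\ref{second}).
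\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Let $m$ be a subgradient of $p$ at $h$. Convexity and $\chi(h)<\infty$ give a constant $K_0$ with $p(h+t)-p(h)\le mt+K_0t^2$ for $|t|\le1$. Put $z=\pi\Sigma_L/|B_L|-m$, with $\pi$ as in Lemma \ref{lemE}. This quantity is bounded by Lemma \ref{lemU}, so after enlarging $K_0$ we may assume $|z|\le2K_0$. The entropy inequality and (\ref{pupper}) give
\[
tz|B_L|\le D(\pi_{B_L}|\nu_{B_L})+K_0t^2|B_L|,\qquad|t|\le1.
\]
Taking $t=z/(2K_0)$ we get $z^2\le C(\delta(L)+e^{-cL})/L$.

For $i\in B_L$, the translates of $\nu_{8L}^\pm$ centred at $i$ are regular on $B_{4L}$. By Lemma \ref{lemS},
\[
\delta(8L)\le\nu_{4L}^+x_i-\nu_{4L}^-x_i+2e^{-cL}.
\]
Averaging over $i\in B_L$ and using the bound on $z$ for both signs, we obtain
\[
8L\,\delta(8L)\le C\sqrt{L\,\delta(L)}+1.
\]
So $L\delta(L)$ is bounded along a sequence $8^kL_0$, and by (\ref{mono}) it is bounded.
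\end{proof}

\section{Disagreement percolation and proof of Proposition \ref{prop2}.}\label{secP}
The bound $\delta(L)=O(1/L)$ leaves room for the boundary to act only along paths of length $O(L)$. Such paths are nearly straight at most scales, and we show that this is too unlikely. This is the tortuosity principle of Aizenman and Burchard \cite{A-B}, used in \cite{D-X} and \cite{A-H-P}. In our situation a first moment argument suffices. The percolation is that of Sheffield's cluster swapping \cite{Sh}.

Let $X\sim\nu_L^+$ and $Y\sim\nu_L^-$ be independent, extended by their boundary values, and put $u=X-Y$. Given $X$ and $Y$, open each edge $ij$ meeting $B_L$ independently with probability
\[
1-\exp\big(-J(u_i)_+(u_j)_+\big).
\]
Let $P_L$ be the resulting law and $\cC$ the set of sites joined to $\partial B_L$ by open edges.

Changing the sign of $u_i$ with $X+Y$ fixed exchanges $X_i$ and $Y_i$, which preserves the one site terms. Moreover $2(X_iX_j+Y_iY_j)=(X_i+Y_i)(X_j+Y_j)+u_iu_j$. So, given $X+Y$ and $(|u_i|)$, the signs of $u$ form an Ising model with couplings $\frac J2|u_iu_j|$, no field and plus boundary condition. The set $\cC$ is its Fortuin-Kasteleyn boundary cluster. The Edwards-Sokal coupling \cite{Gr} gives
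\begin{equation}\label{ES}
P_L(i\in\cC)=E\sgn(u_i),\qquad\delta(L)=E[u_01_{\{0\in\cC\}}]\le C\,P_L(0\in\cC)^{1/2}.
\end{equation}

\begin{lem}\label{lemDom}
Consider $k$ boxes of radius $R$ in $B_{0.9L}$, at mutual distance at least two. Condition on $X,Y$ outside the boxes and on the edges that do not meet them. Outside an event of probability $CkRe^{-R}$, the configurations of edges meeting the boxes are dominated by independent translates of $P_R$.
\end{lem}
\begin{proof}
Discard the event that a spin of $X$ or $Y$ on the boundary of one of the boxes lies outside $[-R,R]$. Inside the boxes the configurations are conditionally independent. Those of $X$ are dominated by $\nu_R^+$, and those of $Y$ dominate $\nu_R^-$. The edge probabilities increase with $X$ and decrease with $Y$.
\end{proof}

\begin{lem}\label{lemArm}
If $\delta(L)=O(1/L)$, there is $C_1\ge1$ such that, whenever $r\ge1$ and $B_r(i)\subset B_{0.8L}$,
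\[
P_L(i\in\cC)\le C_1/L,\qquad P_L(\cC\text{ meets }B_r(i))\le8C_1r/L.
\]
\end{lem}
\begin{proof}
Let $i\in B_{0.8L}$. By (\ref{ES}), $P_L(i\in\cC)$ is at most twice the total variation distance between the laws of $X_i$ and $Y_i$. By (\ref{onesite}) and a monotone coupling of the neighbours, this distance is at most $C\sum_{j\sim i}(\nu_L^+x_j-\nu_L^-x_j)$. Lemma \ref{lemS} on boxes of radius $\lfloor L/20\rfloor$ bounds the sum by $C/L$. For the second estimate, $\cC$ must contain one of the $8r$ sites at distance $r$ from $i$.
\end{proof}

Define $q(L)=P_L(\cC\text{ meets }B_{L/2})$.

\begin{lem}\label{lemTort}
If $\delta(L)=O(1/L)$, then $q(L)\to0$.
\end{lem}
\begin{proof}
Fix $A\ge1$. By Lemma \ref{lemArm}, $|\cC\cap B_{3L/4}|>AL$ has probability at most $3C_1/A$. Let $\mathcal A$ be the event that $\cC\cap B_{3L/4}$ contains a self-avoiding path $\gamma(0),\dots,\gamma(n)$ with $n\le AL$ and $|\gamma(n)-\gamma(0)|\ge L/5$. Then $q(L)\le3C_1/A+P_L(\mathcal A)$. It suffices to show that $P_L(\mathcal A)\to0$ for each $A$.

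Fix an integer $\ell\ge1$ and put $\kappa=1/(20A)$. Let $s$ range over the powers of two in $[L^{1/3},L^{2/3}]$, and set $R=\lfloor\kappa s/4\rfloor$ and $r=\lfloor R/(16C_1)\rfloor$. Call $i\in\cC\cap B_{3L/4}$ \emph{$s$-aligned} if there is $w\in\Z^2$ with $\kappa s\le|w|\le s$ such that $\cC$ meets $B_{r/2}(i+kw)$ for all $k=1,\dots,\ell$. Constants in this proof may depend on $A$ but not on $\ell$.

Step 1: aligned sites are rare. Choose at most $C\ell^2$ admissible vectors $w$ so that every admissible vector is within $r/(2\ell)$ of one of them. If $i$ is aligned, then for one of the chosen $w$ the following all occur:
\begin{itemize}
\item $\cC$ meets $B_{(\ell+1)s}(i)$;
\item $i$ is joined to $\partial B_R(i)$;
\item $B_r(i+kw)$ is joined to $\partial B_R(i+kw)$ for $k=1,\dots,\ell$.
\end{itemize}
The boxes $B_R(i+kw)$, $0\le k\le\ell$, are at mutual distance at least $2R$. The first event is determined by edges that do not meet them. Lemmas \ref{lemDom} and \ref{lemArm} give
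\[
P_L(i\text{ is $s$-aligned})\le C\ell^2\Big(\frac{8C_1(\ell+1)s}{L}\cdot\frac{C_1}R\cdot2^{-\ell}+C\ell Re^{-R}\Big).
\]
So the expected number of $s$-aligned sites is at most $C\ell^32^{-\ell}L+o(L)$, uniformly in $s$.

Step 2: on $\mathcal A$ there are many aligned sites. Extend $\gamma$ to $\Z$ by constants on both sides, and put $v_s(t)=(\gamma(t+s)-\gamma(t))/s$. Then $|v_s|\le1$, $v_s$ is supported in $(-s,n)$, and $\sum_tv_s(t)=\gamma(n)-\gamma(0)$. Hence at least $L/5-\kappa n-s\ge L/10$ times $t\in[0,n)$ satisfy $|v_s(t)|\ge\kappa$.

We have $v_{2s}=\frac12(v_s+v_s(\cdot+s))$. By the parallelogram identity in $\ell^2(\Z;\R^2)$,
\[
\sum_{s=1,2,4,\dots}\|v_s(\cdot+s)-v_s\|_2^2=4\sum_{s=1,2,4,\dots}\big(\|v_s\|_2^2-\|v_{2s}\|_2^2\big)\le4n.
\]
Fix $\theta>0$, independent of $L$ and $s$, with $\ell^2\theta s\le r/2$. Call $(s,t)$ bad if
\[
|v_s(t+(k+1)s)-v_s(t+ks)|>\theta\qquad\text{for some }0\le k<\ell.
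\]
There are at most $4\ell AL/\theta^2$ bad pairs in total. If $(s,t)$ is not bad, then
\[
|\gamma(t+ks)-\gamma(t)-ks\,v_s(t)|\le\ell^2\theta s\le r/2,\qquad 1\le k\le\ell.
\]
If also $|v_s(t)|\ge\kappa$, then $\gamma(t)$ is $s$-aligned, with $w=sv_s(t)$. The number of scales $s$ tends to infinity with $L$, and $\gamma$ is self-avoiding. So on $\mathcal A$, for large $L$, the number of $s$-aligned sites averaged over $s$ is at least $L/20$.

The two steps give $\limsup_LP_L(\mathcal A)\le C\ell^32^{-\ell}$. Now let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Cover each of the spheres $\{|j|=10L\}$ and $\{|j|=15L\}$ by a bounded number of boxes $B_{L/2}(z)$ centred on it. An open path from $B_{10L}$ to $\partial B_{20L}$ joins $B_{L/2}(z)$ to $\partial B_L(z)$ for one centre $z$ on each sphere. By Lemma \ref{lemDom},
\[
q(20L)\le Cq(L)^2+e^{-L/2}.
\]
Thus $y(L)=q(L)+e^{-L/8}$ satisfies $y(20L)\le C_2y(L)^2$ for $L\ge L_*$. This step did not use the hypothesis on $\delta$, and $C_2,L_*$ are uniform for fields in bounded sets.

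By Lemma \ref{lemTort} there is $L_0\ge L_*$ with $C_2y(L_0)<1/2$ at the field $h$. Since $q(L_0)$ is continuous in the field, the same holds in a neighbourhood of $h$. There $C_2y(20^kL_0)\le2^{-2^k}$ for all $k$. By (\ref{ES}) and (\ref{mono}), $\delta$ decays rapidly.
\end{proof}

\section{Sweeping out inequality and proof of Proposition \ref{prop3}.}\label{secS}
Assume that $\delta$ decays rapidly. We construct a Markov chain that preserves $\nu_N$ and contracts the $\ell^1$ distance, and then show that its iterates contract Euclidean gradients. All constants are independent of $N$.

Let $m$ be a large integer and $N$ a large multiple of $30m$. For $k=1,2,3$, let $T_k$ be the set of sites of the torus with a coordinate congruent to $10km$ modulo $30m$. As there are only two coordinates,
\begin{equation}\label{three}
\text{no site is within distance $3m$ of all of }T_1,T_2,T_3.
\end{equation}
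A \emph{sweep} resamples $\Gamma_0$ and then $\Gamma_1$ from their conditional laws. A \emph{round} consists of:
\begin{enumerate}
\item a sweep;
\item the dynamics (\ref{lang}) for one unit of time;
\item resampling $T_1^c$, then $T_2^c$, then $T_3^c$;
\item a sweep.
\end{enumerate}
Let $Q$ be the transition kernel of a round. It preserves $\nu_N$.

We realize the chain with independent random variables attached to the sites, which we call the noise. In (2) these are the Brownian motions. In (3) we order the sites of each square. Each spin is drawn from its conditional law given the boundary and the earlier spins, by applying the quantile function to a uniform variable.

In a sweep we use the Poisson coupling, see \cite{A-S}. To draw from a positive density $f$, take a unit Poisson process on $\R\times(0,\infty)$ and return the first coordinate of the point $(y,t)$ that minimizes $t/f(y)$. If $f'/f$ is increasing, comparing the two minima shows that the output for $f'$ is at least the output for $f$. By Mecke's formula, the two outputs coincide with probability
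\[
\int\Big(\int\max\Big\{\frac{f(z)}{f(y)},\frac{f'(z)}{f'(y)}\Big\}dz\Big)^{-1}dy\ge\frac{\int\min\{f,f'\}}{\int\max\{f,f'\}}.
\]
So the outputs for $\mu_a$ and $\mu_{a'}$ are ordered as $a$ and $a'$ are, and by (\ref{onesite}) they differ with probability at most $C|a-a'|$. With common noise, every step of the chain preserves the order.

Below $X^n$ is the state after $n$ rounds, and $u$ is the difference of two copies of the chain. Until $m$ is fixed, constants $C,c$ do not depend on it.

\begin{lem}\label{lemProp}
There is $A\le e^{Cm^2}$ with the following properties.
\begin{enumerate}
\item[(a)] Two copies started from $x,x'$ with common noise differ after one round with probability at most $A\|x-x'\|_1$.
\item[(b)] Let two copies start from the same point and use the same noise, except that some of the variables attached to one site $k$ are resampled independently. After $n\ge1$ rounds,
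\[
\sum_je^{|j-k|}\big(E|u_j|+P(u_j\ne0)\big)\le A^n.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Lambda$ be a single site or one of the squares in (3). By (H2), covariances of spins under $\E^{\Lambda,\omega}$ are at most $e^{Cm^2}$. Up to a constant factor they bound the derivatives of the means with respect to $\omega$. With common noise, the outputs for $\omega$ and $\omega'$ lie between those for $\omega\wedge\omega'$ and $\omega\vee\omega'$. Hence
\[
E|u_j|\le e^{Cm^2}\sum_{l\in\partial\Lambda}|\omega_l-\omega_l'|,\qquad j\in\Lambda.
\]
If the noise in $\Lambda$ is not common, the same holds after adding the two standard deviations, which are at most $e^{Cm^2}$.

During (2), since $\phi''$ is bounded below, $\frac d{dt}|u_j|\le C|u_j|+J\sum_{l\sim j}|u_l|$ at every site with common noise. At the site $k$, It\^o's formula gives the same bound for the drift, with $(1+u_k^2)^{1/2}$ in place of $|u_k|$.

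So in case (a) each step multiplies $E\|u\|_1$ by at most $e^{Cm^2}$. In case (b) it multiplies $1+\sum_je^{|j-k|}E|u_j|$ by at most $e^{Cm^2}$. Finally, in the last sweep a site $j$ with common noise receives different values with conditional probability at most $C\sum_{l\sim j}|u_l|$.
\end{proof}

The next lemma says that one round nearly forgets the initial configuration, however large its spins are. Its comparison step follows an idea of Martinelli and Olivieri \cite{M-O}.

\begin{lem}\label{lemForget}
Let two copies $X,X'$ enter step (2) in arbitrary configurations and then use common noise. At the end of the round, for all $j$,
\[
Ee^{|X_j|}\le C,\qquad E|X_j-X_j'|\le\epsilon_m:=Cm^8(\delta(m)+e^{-cm}).
\]
\end{lem}
\begin{proof}
Start (\ref{lang}) from a constant configuration and let $y(t)=E\cosh X_0(t)$. The law is translation invariant and $\sinh$ is increasing, so the interaction makes a nonpositive contribution to $y'$. By (\ref{phase}) and Jensen's inequality,
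\[
y'\le C-c\,y(\log y)^{1+\epsilon}.
\]
Since $1/(y(\log y)^{1+\epsilon})$ is integrable at infinity, $y(1)\le C$ whatever the initial constant. Every configuration lies between two constant ones. Hence $Ee^{|X_j|}\le C$ after step (2). By Lemma \ref{lemU} and H\"older's inequality, such a bound persists through the remaining steps.

Let $Y$ be a stationary copy with the same noise. It suffices to bound $E|X_j-Y_j|$. After step (2) replace $X$ by $X\vee Y$; the case of $X\wedge Y$ is symmetric. Let $X^{(0)}\ge Y^{(0)}$ be these configurations and $X^{(k)}\ge Y^{(k)}$ those after resampling $T_k^c$. Put
\[
e_k(i)=E(X_i^{(k)}-Y_i^{(k)})=EX_i^{(k)}-\nu_Nx_i.
\]
We claim that, with $T=T_k\cap B_m(i)$,
\begin{equation}\label{rec}
e_k(i)\le\delta(m)+Ce^{-cm}+Cm^2\sum_{j\in T}e_{k-1}(j).
\end{equation}

Let $\nu^+$ be the translate of $\nu_m^+$ centred at $i$, and let $\Phi(z)=\nu^+(x_i\,|\,x_T=z)$. This function is increasing. On $[-m,m]^T$, Lemma \ref{lemU} bounds $|\Phi|$ by $Cm$. It also bounds the conditional covariances, and hence the partial derivatives of $\Phi$, by $Cm^2$. Write $[z]$ for $z_T$ with its coordinates truncated to $[-m,m]$.

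The law of $X^{(k)}$ is invariant under $\E^{B_m(i)\setminus T}$, and $X^{(k)}=X^{(k-1)}$ on $T$. Its spins on $T\cup\partial B_m(i)$ lie in $[-m,m]$ except with probability $e^{-cm}$. Monotonicity in the boundary condition gives
\[
EX_i^{(k)}\le E\Phi([X^{(k-1)}])+e^{-cm}\le E\Phi([Y^{(k-1)}])+Cm^2\sum_{j\in T}e_{k-1}(j)+e^{-cm}.
\]
As $Y^{(k-1)}$ has law $\nu_N$, Lemma \ref{lemS} gives
\[
E\Phi([Y^{(k-1)}])\le\nu^+\Phi+e^{-cm}=\nu_m^+x_0+e^{-cm}\le\nu_Nx_i+\delta(m)+Ce^{-cm}.
\]
This proves (\ref{rec}).

Apply (\ref{rec}) for $k=3,2,1$ in turn. By (\ref{three}) no term containing $e_0$ survives, so $e_3(i)\le Cm^8(\delta(m)+e^{-cm})$. The last sweep multiplies the bound on $\max_jE|X_j-Y_j|$ by at most a constant.
\end{proof}

Fix an initial configuration $x$. For $i\in\Gamma_0$ let $a_i=J\sum_{j\sim i}x_j$. Let $\sigma_i$ be the first value drawn at $i$, minus its mean. It is a function of a single Poisson process, and $E\sigma_i^4\le C$. The function $Q^ng$ depends on $x$ only through the $a_i$, and
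\begin{equation}\label{score}
\partial_{a_i}Q^ng=E[g(X^n)\sigma_i].
\end{equation}
Add to the noise at $i$ an independent copy of this Poisson process. Let $X^{n,i}$ and $\sigma_i'$ be obtained by using the copy in place of the original.

\begin{lem}\label{lemContr}
If $m$ is large, two copies started from $x,x'$ with common noise satisfy $E\|u\|_1\le\frac12\|x-x'\|_1$ after one round.
\end{lem}
\begin{proof}
Since $X^{1,i}$ is independent of $\sigma_i$, we have $\partial_{a_i}Qx_j=E[(X_j^1-X_j^{1,i})\sigma_i]$. Use the inequality $\|Z\|_{L^2}\le\|Z\|_{L^1}^{1/3}\|Z\|_{L^4}^{2/3}$ and the last two lemmas:
\[
\sum_j|\partial_{a_i}Qx_j|\le C\sum_j\min\{\epsilon_m,\,e^{Cm^2-|i-j|}\}^{1/3}\le Cm^4\epsilon_m^{1/3}+Ce^{-m}.
\]
The right hand side tends to zero because $\delta$ decays rapidly. If $x\le x'$, then $E\|u\|_1$ is the increment of $\sum_jQx_j$ from $x$ to $x'$, and the lemma follows. In general apply this to $x\wedge x'$ and $x\vee x'$.
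\end{proof}

Fix such an $m$; constants may now depend on it. Write $\Var_{Q^n}(g)=Q^ng^2-(Q^ng)^2$. Below $g$ is bounded and $C^1$ with bounded gradient. The passage from $\ell^1$ to the Euclidean norm goes through a reverse Poincar\'e inequality with summable constants.

\begin{lem}\label{lemRev}
For $n\ge1$ we have $\|\nabla Q^ng\|^2\le\kappa_n\Var_{Q^n}(g)$ pointwise, with $\kappa_n=Cn^42^{-n/2}$.
\end{lem}
\begin{proof}
For $i\in\Gamma_0$ let
\[
\mathcal B_i=\{X^n\ne X^{n,i}\},\qquad Z_i=(\sigma_i-\sigma_i')1_{\mathcal B_i}.
\]
Exchanging the two Poisson processes at $i$ preserves $\mathcal B_i$, preserves $g(X^n)1_{\mathcal B_i^c}$, and changes the sign of $\sigma_i-\sigma_i'$. Also $\sigma_i'$ is independent of $X^n$. Hence $EZ_i=0$ and, by (\ref{score}),
\begin{equation}\label{cov}
\partial_{a_i}Q^ng=\Cov(g(X^n),Z_i).
\end{equation}
Use Lemma \ref{lemProp}(b) for the first round, Lemma \ref{lemContr} for the intermediate ones and Lemma \ref{lemProp}(a) for the last. This gives $P(\mathcal B_i)\le C2^{-n}$, so that $\|Z_i\|_{L^2}\le C2^{-n/4}$.

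Let $Z_i^{(k)}$ be obtained by resampling all the noise at a site $k$. Suppose $r=|i-k|\ge1$, so that $\sigma_i-\sigma_i'$ is unchanged. The indicator of $\mathcal B_i$ is also unchanged if both of the following hold:
\begin{itemize}
\item before and after the resampling, $X^n=X^{n,i}$ outside $B_{r/2}(i)$;
\item the resampling changes neither $X^n$ nor $X^{n,i}$ inside $B_{r/2}(i)$.
\end{itemize}
By Lemma \ref{lemProp}(b) this fails with probability at most $4A^ne^{-r/2}$. Therefore, for all $i$ and $k$,
\[
\|Z_i-Z_i^{(k)}\|_{L^2}\le C\min\{2^{-n/4},\,A^ne^{-|i-k|/8}\}=:\beta_{ik}.
\]
The row and column sums of $\beta$ are at most $Cn^22^{-n/4}$. The Efron-Stein inequality and Schur's test give
\[
\Var\Big(\sum_iv_iZ_i\Big)\le\sum_k\Big(\sum_i\beta_{ik}|v_i|\Big)^2\le Cn^42^{-n/2}\sum_iv_i^2.
\]
By (\ref{cov}) and duality, $\sum_i(\partial_{a_i}Q^ng)^2\le Cn^42^{-n/2}\Var_{Q^n}(g)$. The linear map $x\mapsto(a_i)$ has norm at most $4J$, and the lemma follows.
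\end{proof}

We also need two estimates for a single round. Each kernel $P$ among those composing $Q$ satisfies $\|\nabla Pg\|^2\le CP\|\nabla g\|^2$, and $P(x,\cdot)$ satisfies (\ref{LS}) with a constant $C$ independent of $x$. For (\ref{lang}) these are the Bakry-\'Emery estimates \cite{B-G-L}, since the Hessian of $H$ is at least $\inf\phi''$. For a resampling $\E^U$ the second is (H2). The first follows from
\[
\nabla_i\E^Ug=\E^U\nabla_ig+J\sum_{j\in U,\,j\sim i}\Cov_{\E^U}(g,x_j),\qquad i\notin U,
\]
and the Poincar\'e inequality on the component of $U$ containing $j$. Decomposing the variance, or applying Herbst's bound, one kernel at a time, we get
\begin{equation}\label{oneround}
\Var_Q(g)\le C_3\,Q\|\nabla g\|^2,\qquad Qe^g\le\exp\big(Qg+C_3\Lip(g)^2\big).
\end{equation}

\begin{lem}[Sweeping out inequality]\label{lemSweep}
For $n\ge1$, $\|\nabla Q^ng\|^2\le C\kappa_n\,Q^n\|\nabla g\|^2$.
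\end{lem}
\begin{proof}
By (\ref{oneround}) and Lemma \ref{lemRev},
\[
\Var_{Q^{n+1}}(g)=Q\Var_{Q^n}(g)+\Var_Q(Q^ng)\le(1+C_3\kappa_n)\,Q\Var_{Q^n}(g).
\]
By induction, $\Var_{Q^n}(g)\le C_3\prod_{k\ge1}(1+C_3\kappa_k)\,Q^n\|\nabla g\|^2$, and the product converges. Now apply Lemma \ref{lemRev} once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
By Lemma \ref{lemS} on boxes centred at $i$, $\nu_L^+x_i-\nu_L^-x_i\to0$ for each fixed $i$. The coupling of that lemma then shows that, on any finite set, the marginal of $\nu_L^+$ converges to the marginal of every tempered Gibbs measure. So there is only one such measure $\nu$, and $\nu_N\to\nu$.

For concentration we argue as in \cite{D-G-W}. By the invariance of $\nu_N$, (\ref{oneround}) and Lemma \ref{lemSweep},
\[
\nu_Ne^g\le\nu_N(e^{Q^ng})\exp\Big(C_3\sum_{k=0}^{n-1}\Lip(Q^kg)^2\Big)\le\nu_N(e^{Q^ng})\,e^{C\Lip(g)^2}.
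\]
The functions $Q^ng$ are uniformly bounded, have mean $\nu_Ng$, and have Lipschitz constants tending to zero. Hence $Q^ng\to\nu_Ng$ pointwise. By mollification, $\nu_N$ satisfies (\ref{GC}) on all of $\cL$, with a constant independent of $N$. Letting $N\to\infty$ proves (\ref{GC}) for $\nu$.
\end{proof}

\section{Proof of Theorem \ref{thmB}.}\label{secF}
Assume (a). By Propositions \ref{prop1} and \ref{prop2}, $\delta$ decays rapidly at every field near $h$. At each of these fields, Proposition \ref{prop3} shows that the tempered Gibbs measure is unique and has Gaussian concentration. By Theorem \ref{thmA} it satisfies the log-Sobolev inequality. Thus (a) at $h$ implies (c) in a neighbourhood of $h$, and clearly (c) implies (b).

Assume that a tempered Gibbs measure $\pi$ satisfies (\ref{LS}) with constant $c$. Herbst's bound extends to linear functions by truncation. Applied to $t\Sigma_L$ and $-t\Sigma_L$ it gives
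\[
\log\pi e^{t\Sigma_L}+\log\pi e^{-t\Sigma_L}\le\tfrac c2\,t^2|B_L|.
\]
By (\ref{plower}), $p(h+t)+p(h-t)-2p(h)\le ct^2/2$. So $\chi(h)\le c/2$, and (b) implies (a).

The three statements are therefore equivalent, and they hold on an open set of fields. A convex function on $\R$ has a finite second derivative almost everywhere, so the complement of this set has measure zero.\qed

\end{document}
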